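\documentclass[10pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsthm,amsmath}

\title{Homogenization of random convolution energies\\ in domains perforated at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}

\def\e{\varepsilon}
\def\ZZ{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\cM{\mathcal{M}}
\def\cX{\mathcal{X}}
\def\EE{\mathbf{E}}
\def\PP{\mathbf{P}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} We consider convolution energies with random coefficients on the perforated domains generated by Mandelbrot's fractal percolation, whose holes have all sizes between the range of the interaction and the size of the domain. In every dimension $d\ge2$, if the retention probability is close to one, the energies divided by an exact power of the range $\Gamma$-converge almost surely, along the whole sequence. The limit is a random, densely defined, local Markovian form carried by the limit fractal. The exponent and the form do not depend on the coefficients, which only contribute a deterministic factor. As an application, renormalized effective conductances converge, and their limit is positive whenever the electrodes stay connected. The proof combines Poincar\'e inequalities that are uniform in the number of scales with a contraction estimate for the derivative of the energy with respect to the medium.
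\bigskip

\section{Introduction}
This paper deals with energies of the form
\begin{equation}\label{intro1}
{1\over\e^{d+2}}\int_{E_\e\times E_\e} b^\omega\Bigl({x\over\e},{x'\over\e}\Bigr)(u(x)-u(x'))^2\,dx\,dx',
\end{equation}
where $b^\omega$ is a stationary random kernel and $E_\e$ is a random perforated domain. Braides and Piatnitski \cite{BP} treated well-separated Lipschitz holes of size comparable to $\e$, and showed that \eqref{intro1} then $\Gamma$-converges to a deterministic integral $\int\langle A_{\rm hom}\nabla u,\nabla u\rangle\,dx$. Related results for operators and for degenerate media are in \cite{PZ,Fa}. In all these works the medium looks homogeneous on scales much larger than $\e$. We ask what replaces homogenization when this fails, because a fixed proportion of the material is removed on every scale between $\e$ and $1$.

The standard model of such a porous medium is {\em fractal percolation} \cite{Ma,CCD}. The unit cube is divided into $N^d$ equal cubes, each of them is retained with probability $p$, and the operation is repeated inside the retained cubes. Let $F_n$ be the energy \eqref{intro1} on the set obtained after $n$ steps, with $\e=N^{-n}$. This set has vanishing volume, a great number of components, and bottlenecks of all sizes, so that extension operators are not available. There is no cell formula either, since each hole acts on a medium already modified by all the smaller ones.

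We prove that for all $d\ge2$ and $N\ge2$, if $p$ is close enough to $1$, there exist a number $\rho\in(0,p]$ and a random quadratic functional $F$ such that almost surely
\begin{equation}\label{intro2}
\mathop{\Gamma\hbox{-lim}}_{n\to\infty}\ \rho^{-n}F_n=\gamma\,F
\end{equation}
with respect to uniform convergence (Theorem \ref{main}). The functional $F$ is a densely defined local Markovian form, and it vanishes only on functions that are constant on connected components. Both $\rho$ and $F$ are determined by the perforation alone: the kernel $b^\omega$ is homogenized into the single number $\gamma>0$. The resistor network on the retained cubes has the same limit. In particular, effective conductances are asymptotic to a random multiple of $\rho^n$ (Theorem \ref{cond}).

Limits like \eqref{intro2} have a long history on deterministic fractals; see Kozlov \cite{Ko} for $\Gamma$-convergence on the gasket. On Sierpi\'nski carpets, subsequential limits were constructed in the plane by Barlow and Bass \cite{BB1} and by Kusuoka and Zhou \cite{KZ}, and in higher dimension in \cite{BB2}. Uniqueness was proved in \cite{BBKT} and convergence of the renormalized resistances by Cao and Chen \cite{CC}. Random conductances on a fixed carpet are homogenized in \cite{SH}. This theory rests on the exact local symmetries of the carpet. On random fractals, energy forms are known in the finitely ramified case \cite{Ha}, for carpets with the same pattern in all cubes of a generation \cite{HKKZ}, and, by the work of Miller and Yuan \cite{MY} with resistance forms, on gaskets of planar conformal loop ensembles. Fractal percolation is infinitely ramified and has no symmetry other than in law, and for $d\ge3$ neither planarity nor resistances between points can be used. We have found no construction of an energy form on it in the literature.

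The proof has two parts. First, an induction on scales gives Poincar\'e inequalities and partitions of unity whose constants do not deteriorate with the number of generations. The general scheme, in which homogenization restores the constants at each step and an isolated defect is tolerated, comes from \cite{BK,SZ} and is close in spirit to the coarse graining of \cite{AK,ABK}. We use the subadditive quantity of \cite{DMM} and, as in \cite{AS}, a scale on which it is nearly additive. Uniform estimates can only give subsequential limits. To obtain convergence we join the media of generations $n$ and $n+1$ by a segment. We then show that, on harmonic functions, the derivative of the energy along this segment is a deterministic multiple of the energy, up to a relative error that is halved at each step of the induction.

The result is restricted to $p$ close to $1$, and the rest of the percolating phase remains open. We also do not choose a reference measure on the fractal, so the theorem concerns energies and minimum problems rather than evolution equations.

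\smallskip
The paper is organized as follows. Section \ref{s2} describes the model. Section \ref{s3} contains the induction on scales, and Section \ref{s4} derives from it a compactness theorem. In Section \ref{s5} we prove the contraction estimate and define $\rho$ and $\gamma$. The $\Gamma$-convergence theorem is proved in Section \ref{s6} and applied to effective conductances in Section \ref{s7}.

\section{Setting of the problem}\label{s2}
Fix integers $d,N\ge2$ and $p\in(0,1)$, and let $D=[0,1]^d$, $\e_n=N^{-n}$, $\cS_0=\{D\}$. The family $\cS_{n+1}$ is obtained by dividing each cube of $\cS_n$ into $N^d$ cubes of side $\e_{n+1}$ and retaining each of them independently with probability $p$. Two cubes of equal size are {\em adjacent} if they share a $(d-1)$-dimensional face. Connectedness and graph distance always refer to this relation. We denote by $D_n$ the union of the cubes of $\cS_n$, and set
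$$
E_n=\{x\in D_n:\ \dist_\infty(x,\partial D_n)>\e_n/4\}.
$$

Let $b^\omega$ be a symmetric measurable random kernel on $\rr^d\times\rr^d$, independent of the percolation, such that for some $\Lambda\ge4$
\begin{equation}\label{bb}
\Lambda^{-1}\chi_{\{|x-x'|<1/\Lambda\}}\le b^\omega(x,x')\le\Lambda\,\chi_{\{|x-x'|<1/4\}}.
\end{equation}
We assume that its law is invariant under the affine isometries preserving $\ZZ^d$, and that its restrictions to $A\times\rr^d$ and $A'\times\rr^d$ are independent if $\dist_\infty(A,A')\ge1$. For $u\in L^2(D)$ we define
\begin{eqnarray*}
F_n(u)&=&{1\over\e_n^{d+2}}\int_{E_n\times E_n}b^\omega\Bigl({x\over\e_n},{x'\over\e_n}\Bigr)(u(x)-u(x'))^2\,dx\,dx',\\
G_n(u)&=&{1\over2\e_n^{d+2}}\sum_{(Q,Q')}\int_{Q\times Q'}(u(x)-u(x'))^2\,dx\,dx',
\end{eqnarray*}
the sum being over ordered pairs of equal or adjacent cubes of $\cS_n$. Averaging $u$ on each cube decreases $G_n$. On functions that are constant on cubes, $G_n$ is the energy of the network $\cS_n$ with conductances $\e_n^{d-2}$. Hence the means of $u$ on two cubes of the same component of $\cS_n$ satisfy
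\begin{equation}\label{chain}
G_n(u)\ge\e_n^{2d-2}(u_Q-u_{Q'})^2 .
\end{equation}

\begin{definition}[convergence]\label{dconv}
Let $\cX$ be the space of uniform limits $f$ of $N$-adic step functions on $D$ such that the largest oscillation of $f$ on the union of two adjacent cubes of $\cS_n$ tends to $0$. We set $\|f\|=\lim_n\|f\|_{L^\infty(D_n)}$ and identify functions at distance zero. We write $u_n\to f$ if $\|u_n-f\|_{L^\infty(D_n)}\to0$.
\end{definition}

The space $\cX$ contains the continuous functions on $D$. It is complete, being isometric to a closed subspace of the continuous functions on the compact set of decreasing sequences $Q_n\in\cS_n$.

\begin{definition}[regular obstacles]\label{dobst}
Let $r=2^{d+2}$. Let $g_\lambda^-\le g_\lambda^+$, $\lambda\in[0,1]$, be bounded measurable functions on $D$, with $[g^-_\lambda,g^+_\lambda]$ increasing in $\lambda$. The family is {\em regular} if there is $C$ with the following property. For all $j$ and $Q\in\cS_j$, the functions $g^\pm_\lambda$ are constant on the union of the cubes of $\cS_j$ within graph distance $2r$ of $Q$, except for $\lambda$ in at most $C$ intervals of length $C\e_j$. We write
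$$
\cM_\lambda(H)=\min\{H(u):\ g^-_\lambda\le u\le g^+_\lambda\}.
$$
\end{definition}

\begin{remark}[crossings]\label{rcross}\rm
For $p$ close to $1$, with positive probability two opposite faces of $D$ are joined by a connected subset of $\cS_n$ for every $n$. The argument is that of \cite{CCD}. Call every cube $0$-sound, and call it $j$-sound if all but at most one of its $N^{2d}$ second-generation subcubes are retained and $(j-1)$-sound. The probability $\pi_j$ of the contrary satisfies $\pi_j\le C(1-p)+C\pi_{j-1}^2$, and so stays small. The sound subcubes of a chain of sound cubes form a connected set, and the claim follows by induction.
\end{remark}

After a dilation by $N^n$, each of $G_n$, $G_{n+1}$, $F_n$ is $\e_n^{d-2}$ times a double integral. Its kernel is obtained from the family of unit cubes $N^n\cS_n$ by a local random rule that does not depend on $n$, and that makes sense for every family of unit cubes of the grid. For $G_{n+1}$ the rule includes one more step of percolation. Let $b_0$ be the kernel of $G_n$, let $b_1$ be that of either $G_{n+1}$ or $F_n$, and let
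$$
b_s=(1-s)b_0+sb_1,\qquad 0\le s<1.
$$

Let $M=N^m$ be a large number, to be chosen. The {\em cells of level $k$} are the cubes of side $M^k$ of the standard grid, and are indexed by $\ZZ^d$. A {\em layout} of level $k$ is any set $S$ of such cells. Running $m$ steps of percolation inside $S$ gives a layout of level $k-1$, and so on down to a family of unit cubes, on which we place $b_s$. Probabilities refer to this experiment, for a given $S$. For $y\in S$ let $B(y,t)$ be the ball for the graph distance of $S$, and set
$$
e_y(u,v)=\int_y\!\int b_s(x,x')(u(x)-u(x'))(v(x)-v(x'))\,dx'dx,\qquad \cE(u,v;A)=\sum_{y\in A}e_y(u,v).
$$
We omit $v$ if $v=u$ and $A$ if $A=S$, and we write $e^+_y(u)=\cE(u;B(y,r))$. By \eqref{bb} and the definition of $E_n$, $e_y(u)$ depends only on the values of $u$ on $B(y,d)$. We call $u$ {\em harmonic on $A$} if $\cE(u,v)=0$ for all $v\in L^2$ supported in the cells of $A$.

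\subsection{Notation}
Unless we say graph distance, distances between cells are measured by the maximum norm of their indices. A {\em grid cube} of side $t$, a power of $N$, is a cube of $t^d$ cells from the partition with mesh $t$. A path of at most $t$ steps meets at most $2^d$ grid cubes of side $t$. We write $|A|$ for the number of cells in $A$, $\nabla$ for the discrete gradient of functions of cells, $\ell_z(y)=\langle z,y\rangle$, and $R=5r$. Oscillations are essential oscillations.

Constants $C_0$ depend only on $d$ and $N$. Up to the end of the proof of Proposition \ref{pcontr}, constants $C,c$ may also depend on $K_1,K_2$ below, but not on $k$, $s$, the layout, $M$, or the small parameter $\delta$. The parameters are chosen in the order $K_1,K_2,\delta,M,p_0$, each being subject to finitely many conditions in Sections \ref{s3}--\ref{s5}. The symbol $o(1)$ refers to $M\to\infty$ with $\delta$ fixed.

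\section{Poincar\'e inequalities at all scales}\label{s3}
The following notion takes the place of the coerciveness assumption of \cite{BP}.

\begin{definition}[coarse structure]\label{dcoarse}
A {\em coarse structure} of level $k$ consists of a number $\kappa>0$ and of the following random data, for every layout $S$ and every $y\in S$:
\begin{itemize}
\item a label, {\em good} or {\em bad};
\item a linear operator $T_y$, with $T_yu=0$ outside $B(y,r)$ and $\sum_yT_yu=u$;
\item a linear functional $\bar u(y)$ of the restriction of $u$ to $y$, which is a weighted mean if $y$ is good.
\end{itemize}
The data at $y$ are determined by the layout and the randomness within distance $R$ of $y$, through a rule that commutes with the isometries of the grid. If $y$ is good, then for all $u$ and all $y'\in S$ adjacent to $y$
\begin{eqnarray}
\kappa\,|\bar u(y)-\bar u(y')|^2&\le&K_1e^+_y(u),\label{G1}\\
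\cE(T_y1)&\le&K_1\kappa,\label{G2}\\
\cE\bigl(T_y(u-\bar u(y))\bigr)&\le&K_2e_y^+(u).\label{G3}
\end{eqnarray}
\end{definition}

In particular, data at cells more than $3R$ apart are independent.

\begin{theorem}[uniform Poincar\'e inequalities]\label{tcoarse}
There exist $K_1,K_2,M$ and $p_0<1$, depending on $d,N,\Lambda$, such that for $p>p_0$ and all $s$ and $k$ there is a coarse structure of level $k$ in which every cell of every layout is bad with probability at most $q=M^{-5d}$.
\end{theorem}

At level $0$ we take $\kappa=1$ and $T_yu=\chi_yu$, and let $\bar u(y)$ be the mean on the concentric cube of side $1/2$. If $b_1$ comes from $F_n$, all cells are good. If it comes from $G_{n+1}$, a cell is good when no subcube has been removed within distance $r$. Inequalities \eqref{G1}--\eqref{G3} are preserved by convex combinations of kernels, so it suffices to check them for $b_0$ and $b_1$. For each of these they follow from the usual chaining argument for the non-local Poincar\'e inequality. In the case of $F_n$ we use two geometric facts. The part of a cell lying in $N^nE_n$ is a connected union of cubes of side $1/4$ containing the central cube. Moreover, $N^nE_n$ contains the interior of the convex hull of the central cubes of two adjacent cells.

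From now on we suppose that the structure of level $k$ is given, and we divide the energy by $\kappa$, so that $\kappa=1$. The step to level $k+1$ requires some auxiliary results.

\subsection{Cut-off functions and higher integrability}
For $f:S\to\rr$ we set
$$
f\star u=\sum_yf(y)T_yu,\qquad Df(y)=\max_{y'\in B(y,2r)}|f(y')-f(y)|.
$$
On the cells of $B(y,d)$ we have
$$
f\star u-f(y)u-\bar u(y)\bigl(f\star1-f(y)\bigr)=\sum_{y'\in B(y,2r)}(f(y')-f(y))\,T_{y'}(u-\bar u(y)).
$$
Hence, if $Df(y)=0$ or all cells of $B(y,2r)$ are good, \eqref{G1}--\eqref{G3} give the product rule
\begin{equation}\label{prod}
\begin{split}
e_y(f\star1)&\le C_0K_1Df(y)^2,\\
e_y\bigl(f\star u-f(y)u-\bar u(y)\,f\star1\bigr)&\le C\,Df(y)^2\,\cE(u;B(y,3r)).
\end{split}
\end{equation}

To use it near bad cells we flatten $f$. Let $\mathcal N$ be the set of cells of $S$ within distance $12R$ of a bad cell. We define $\hat f$ by replacing $f$ with its mean on each component of $\mathcal N$ of diameter at most $40R$. This operation is linear and preserves constants and positivity. For the graph distance, it multiplies Lipschitz constants by at most $C_0$ and enlarges supports by at most $C_0$.

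A set $U\subset S$ is {\em admissible of size $t_0$} if it is a union of grid cubes of side $t_0$ and the bad cells within distance $100R$ of $U$ form a set of diameter at most $10R$. We then denote by $Z$ the box of radius $11R$ centred at one of these cells, with $Z=\emptyset$ if there are none. We have $D\hat f=0$ on $U\cap Z$, while for $y\in U\setminus Z$ all cells of $B(y,2r)$ are good. Thus \eqref{prod} holds for $\hat f$ at every cell of $U$.

Let $W\subset U$ be a grid cube of side $t\ge C_0$, or the union of two adjacent ones. Since $d\ge2$, the cells of $W$ at distance $1$ from $Z$ form a connected set of bounded size. A function on $W\setminus Z$ can therefore be extended to $W$ by a constant, increasing the norms of its gradient by a factor at most $C_0$. We apply the discrete Sobolev--Poincar\'e inequality to these extensions, chain the boxes $W$, and use \eqref{G1}. For a connected union $A\subset U$ of boundedly many grid cubes of side $t$, and a suitable constant $c_A$, this gives
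\begin{equation}\label{SP}
t^{-d}\sum_{A\setminus Z}|\bar u-c_A|^2\le C_0K_1t^2\Bigl(t^{-d}\sum_{y\in A}e_y^+(u)^\theta\Bigr)^{1/\theta},\qquad \theta\in\Bigl\{{d\over d+2},1\Bigr\}.
\end{equation}

\begin{lemma}[higher integrability]\label{lmeyers}
There is $\beta\in(0,1]$, depending only on $d,N,K_1,K_2$, with the following property. Let $U$ be admissible of size $t_0$, let $C\le t\le t_0$, and let $u$ be harmonic on $A'=\bigcup_{y\in A}B(y,t)\subset U$. Then
\begin{equation}\label{mey}
\sum_{y\in A}e^+_y(u)^a\le C\,t^{d(1-a)}\cE(u;A')^a\qquad\hbox{for }1\le a\le1+\beta.
\end{equation}
\end{lemma}

\begin{proof}
Let $B_\tau=B(y,\tau)$ with $C\le\tau\le t_0$ and $B_{4\tau}\subset A'$. Choose $\chi\ge0$ with $\hat\chi=1$ on $B_\tau$, $\hat\chi=0$ outside $B_{3\tau/2}$ and $D\hat\chi\le C/\tau$. From $\cE(u,\hat\chi\star(u-c))=0$ and \eqref{prod} we get, for every constant $c$,
$$
\cE(u;B_\tau)\le{C\over\tau}\,\cE(u;B_{2\tau})^{1/2}\Bigl(\sum_{B_{2\tau}\setminus Z}|\bar u-c|^2+\cE(u;B_{2\tau})\Bigr)^{1/2}.
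$$
We apply \eqref{SP} to the grid cubes meeting $B_{2\tau}$ whose side is the largest power of $N$ not exceeding $\tau/d$. For every $\eta>0$, with $\theta=d/(d+2)$, we obtain
$$
\tau^{-d}\cE(u;B_\tau)\le\eta\,\tau^{-d}\cE(u;B_{4\tau})+C_\eta\Bigl(\tau^{-d}\sum_{B_{4\tau}}e_y(u)^\theta\Bigr)^{1/\theta}
$$
if $\tau$ is large in terms of $\eta$. For bounded $\tau$ this inequality is trivial. Since $U$ is a union of grid cubes of side $t_0$, $|B_\tau|$ is comparable to $\tau^d$. We can thus use Gehring's lemma in the form of Giaquinta and Modica \cite{GM} (see \cite{ZG} for doubling metric spaces). It states that such inequalities, for one sufficiently small $\eta$, bound the $L^{1+\beta}$-mean of $e_y(u)$ on a ball by its mean on a proportionally larger ball. Covering $A$ with balls of radius $ct$ with bounded overlap gives \eqref{mey}.
\end{proof}

\subsection{Correctors}
A grid cube $Q$ is {\em clean} if all cells of the grid within distance $100R$ of $Q$ belong to $S$ and are good. Let $Q^\circ$ consist of the cells of $Q$ at distance more than $d$ from its complement. For a clean $Q$ of side $L$ and $z\in\rr^d$ we define a symmetric matrix $A(Q)$ by
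$$
|Q|\,\langle A(Q)z,z\rangle=\min\{\cE(\ell_z\star1+v;Q):\ v=0\hbox{ outside }Q^\circ\},
$$
and we set $A(Q)=0$ if $Q$ is not clean. Since $s<1$, the operator of this problem is a compact perturbation of a multiplication operator bounded from below, so the minimum is attained. Let $v^z_Q$ be the minimizer of least $L^2$-norm. It is linear in $z$, and $\cE(v_Q^z)\le C_0K_1|Q||z|^2$ by \eqref{prod}.

By \eqref{G1}, \eqref{G2} and the support property, the means of the functions $T_{y'}1$ on cells near $Q$ are bounded. Hence $|\overline{\ell_z\star1}-\ell_z|\le C|z|$ on $Q$. Moreover $\bar v^z_Q=0$ on $Q\setminus Q^\circ$. Using \eqref{G1} along coordinate lines, we get for $L\ge C$
\begin{equation}\label{corr}
c\,{\rm Id}\le A(Q)\le C\,{\rm Id},\qquad \sum_{Q}\bigl|\overline{\ell_z\star1+v_Q^z}-\ell_z\bigr|^2\le CL^2|Q||z|^2 .
\end{equation}
In the lower bound, the cells outside $Q$ involved in \eqref{G1} contribute at most $C|z|^2L^{d-1}$.

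For the full layout $S=\ZZ^d$, symmetry gives $\EE A(Q)=\sigma(L){\rm Id}$. If $V$ is a larger clean grid cube, then $\sum_{Q\subset V}v_Q^z$ is a competitor for $V$, and by orthogonality
\begin{equation}\label{defect}
\cE\Bigl(\sum_{Q\subset V}v^z_Q-v_V^z\Bigr)=|V|\langle\Delta(V)z,z\rangle,\qquad \Delta(V)={1\over|V|}\sum_{Q\subset V}|Q|A(Q)-A(V).
\end{equation}
In particular $\sigma$ is non-increasing along the powers of $N$.

Fix a small $\delta>0$. Given $L$, let $L_1/L$ be the least power of $N$ above $\delta^{-5}$, and let $L_i=N^{i-1}L_1$ for $1\le i\le I=\lceil\delta^{-4}\rceil$. We choose $L$ as the least power of $N$ above $\delta^{-2}$ such that
$$
\sigma(L)-\sigma(L_I)\le\delta^4 .
$$
Since $\sigma$ is bounded and monotone, $L_I$ is bounded in terms of $\delta$, independently of $k,s,M$. For large $M$ a cube of side at most $L_I$ in the full layout is therefore clean with probability $1-o(1)$, and $\sigma:=\sigma(L)\in[c,C]$. From now on $Q$ denotes a grid cube of side $L$, and
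$$
w^z=\ell_z\star1+\sum_{Q\ {\rm clean}}v^z_Q .
$$

The {\em core} $V^-$ of a grid cube $V$ of side $L_i$ is the union of the cubes $Q$ at distance at least $\delta L_i$ from the complement of $V$. We call $V$ {\em fine} if it is clean and
\begin{equation}\label{fine}
|\Delta(V)|\le\delta^2,\qquad\Bigl|{1\over|V^-|}\sum_{Q\subset V^-}|Q|A(Q)-\sigma\,{\rm Id}\Bigr|\le\delta^2 .
\end{equation}
In the full layout $V$ fails to be fine with probability at most $C\delta^2+o(1)\le\delta/4$. This follows from Markov's inequality for the first condition and from Chebyshev's for the second. By \eqref{defect}, if $V$ is fine and $v=0$ outside $V^\circ$, then
\begin{equation}\label{almost}
|\cE(w^z,v)|\le\delta\,|z|\,|V|^{1/2}\cE(v)^{1/2}.
\end{equation}

\subsection{The induction step}
Consider a layout of level $k+1$. We denote its cells by $Y$, and by $S$ the random layout of level $k$ that it produces. Let $\mathcal U$ be the set of its cells within distance $2r$ of $Y$. We declare $Y$ {\em good} if
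\begin{itemize}
\item[(i)] nothing is removed inside $\mathcal U$ during the $m$ steps that produce $S$;
\item[(ii)] the bad cells of level $k$ inside $\mathcal U$ form a set of diameter at most $10R$;
\item[(iii)] for all $Y'\in\mathcal U$ and $i\le I$, at most a fraction $\delta$ of the grid cubes of side $L_i$ in $Y'$ are not fine.
\end{itemize}
In this case the union of the cells of $B(Y,r)$ is admissible of size $M$.

\begin{lemma}\label{lprob}
We have $\PP(Y\hbox{ is bad})\le q$. Moreover, let $y\subset Y$ be a cell of level $k$, and let $X\ge0$ be determined by $S$ and by the randomness within distance $R$ of $y$, with $X=0$ if $y\notin S$. Then
\begin{equation}\label{dec}
\EE\bigl[X\chi_{\{Y\ {\rm bad}\}}\bigr]\le M^{-3d}\sup_S\EE[X\mid S].
\end{equation}
\end{lemma}

\begin{proof}
We choose $p_0$ so that (i) fails with probability at most $q/3$, and condition on a layout $S$ satisfying (i). Failure of (ii) requires two bad cells more than $10R$ apart, and has probability at most $CM^{2d}q^2$. In (iii), the cubes touching the boundary of $Y'$ are a fraction $o(1)$. The others have the law of the full layout, and split into $2^d$ classes of independent cubes. By Hoeffding's inequality, (iii) fails with probability at most $M^{-10d}$ for large $M$. This proves the first claim.

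Now condition also on the randomness within distance $R$ of $y$. This affects boundedly many cubes in (iii), so the same bound holds. If (ii) fails, there is a bad cell at distance more than $5R$ from $y$, and this has conditional probability at most $CM^dq$. Since $q/3+CM^dq+M^{-10d}\le M^{-3d}$, we get \eqref{dec}.
\end{proof}

\begin{lemma}[approximation by correctors]\label{lapp}
Let $Y$ be good, let $Y'$ be equal or adjacent to $Y$, and let $e^+_Y(u)\le1$. There exist $i\le I$ and vectors $z_V$, indexed by the fine cubes $V\subset Y'$ of side $L_i$, such that
\begin{equation}\label{app1}
|V||z_V|^2\le C\sum_{y\in V}e^+_y(u),\qquad\sigma\sum_V|V^-||z_V|^2\le2,\qquad
\sum_V\Bigl|\sum_{V^-}(\nabla\bar u-z_V)\Bigr|\le C\delta^{1/2}M^{d/2}.
\end{equation}
If $u$ is harmonic on $Y'$, then also
\begin{equation}\label{app2}
\sum_V\cE(u-w^{z_V};V^-)\le C\delta .
\end{equation}
The cores $V^-$ cover all but a fraction $C\delta$ of $Y'$.
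\end{lemma}

\begin{proof}
The last assertion follows from (iii). Let $g$ be the extension of $\bar u$ from $Y'\setminus Z$ to $Y'$. Then $\sum|\nabla g|^2\le C$, and $g=\bar u$ on clean cubes. We use the discrete form of Dorronsoro's inequality \cite{Do},
$$
\sum_{t}t^{-2}\sum_{V\subset Y'\ {\rm of\ side}\ t}\ \min_{\ell\ {\rm affine}}\sum_V|g-\ell|^2\le C_0\sum|\nabla g|^2,
$$
where $t$ runs over the powers of $N$. To check it, extend $g$ by reflection to a torus. For each $t$, apply the first-order Poincar\'e inequality to the frequencies above $1/t$ and the second-order one to the others, and sum by Plancherel's formula.

Thus for some $i\le I$ the least-squares approximations $\ell_{z_V}+c_V$ on the cubes of side $L_i$ satisfy
\begin{equation}\label{flat}
\sum_V\sum_{y\in V}|g-\ell_{z_V}-c_V|^2\le C\delta^4L_i^2 .
\end{equation}
Poincar\'e's inequality on $V$ gives the first bound in \eqref{app1}. Let $0\le\chi_V\le1$ be equal to $1$ on $V^-$ and to $0$ within distance $\delta L_i/2$ of the complement of $V$, with $D\chi_V\le C/(\delta L_i)$. The third bound in \eqref{app1} follows by summing by parts against $\chi_V$, using \eqref{flat}, and applying the Cauchy--Schwarz inequality on $V\setminus V^-$.

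For fine $V$ let $f_V=u-w^{z_V}-c_V$. By \eqref{corr} and \eqref{flat},
$$
\sum_V\cE(f_V;V)\le C,\qquad\sum_V\sum_{y\in V}|\bar f_V(y)|^2\le C\delta^4L_i^2 .
$$
Then \eqref{prod} gives $\sum_V\cE(\chi_V\star f_V)\le C$ and, for $h_V=u$ or $h_V=w^{z_V}$,
$$
\sum_V\Bigl|\cE(h_V,\chi_V\star f_V)-\sum_y\chi_V(y)e_y(h_V,f_V)\Bigr|\le C\delta .
$$
Together with \eqref{almost}, this shows that $\sum_V|\sum_y\chi_V(y)e_y(w^{z_V},f_V)|\le C\delta$. Since $e_y(u)\ge e_y(w^{z_V})+2e_y(w^{z_V},f_V)$, the second bound in \eqref{app1} follows from \eqref{fine}. If $u$ is harmonic, we also have $\sum_V|\sum_y\chi_V(y)e_y(u,f_V)|\le C\delta$, and subtraction gives \eqref{app2}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{tcoarse}}]
We first define a partition of unity that respects the connectivity of the layout of level $k+1$. At each vertex of its grid, the cells of the layout containing that vertex split into connected classes. On a cell $Y'$, let $\zeta_Y$ be the multilinear function whose value at a vertex is the reciprocal of the cardinality of the class of $Y'$ if $Y$ belongs to this class, and $0$ otherwise. Then $\sum_Y\zeta_Y=1$, the function $\zeta_Y$ is continuous across common faces, and it is supported in $B(Y,2^d)$. We evaluate it at the centres of the cells of $S$, so that $D\hat\zeta_Y\le C_0/M$. Let $z(Y,Q)$ be its gradient at the centre of $Q$, in the units of level $k$.

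We take $\sigma M^{d-2}$ as the new value of $\kappa$, and set
$$
T_Yu=\hat\zeta_Y\star u+\sum_{Q\ {\rm clean}}\Bigl({1\over|Q|}\sum_{y\in Q}\bar u(y)\Bigr)v_Q^{z(Y,Q)} .
$$
We let $\bar u(Y)$ be the mean of $\bar u(y)$ over the cells $y\subset Y$ of $S\setminus\mathcal N$, or $0$ if there are none. Since $\sum_Yz(Y,Q)=0$, we have $\sum_YT_Yu=u$. The function $T_Yu$ and its energy are supported in $B(Y,2^{d+1})$. Locality and symmetry are clear, and Lemma \ref{lprob} bounds the probability of bad cells. It remains to prove \eqref{G1}--\eqref{G3} for a good $Y$, and we may assume $e_Y^+(u)\le1$.

Let $Y'$ be adjacent to $Y$ in the direction $j$, and let $g$ extend $\bar u$ from $(Y\cup Y')\setminus Z$ to $Y\cup Y'$. By Poincar\'e's inequality, $\bar u(Y)$ and $\bar u(Y')$ differ from the means of $g$ on $Y$ and $Y'$ by at most $CM^{1-d}$. The difference of these two means is $\pm M^{-d}\sum_y\xi(y)\nabla_jg(y)$, where $\xi$ is $1$-Lipschitz and $0\le\xi\le M$. We apply Lemma \ref{lapp} to both cells and replace $\xi$ by a constant on each core. Outside the cores we use the Cauchy--Schwarz inequality. This gives
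$$
|\bar u(Y)-\bar u(Y')|\le M^{1-d/2}\bigl(C_0\sigma^{-1/2}+C\delta^{1/2}+o(1)\bigr).
$$
Hence \eqref{G1} holds with a constant $C_0$.

On every cube $Q$ we have $\cE(T_Y1;Q)\le CM^{-2}|Q|$. If $Q$ lies in the core of a fine cube of side $L_1$, then $D(\hat\zeta_Y-\ell_{z(Y,Q)})\le C_0L/M^2$ on $Q$, and \eqref{prod} yields
$$
\cE(T_Y1;Q)\le\bigl(C_0\,{\rm tr}\,A(Q)+o(1)\bigr)M^{-2}|Q| .
$$
By (iii) and \eqref{fine}, $\cE(T_Y1)\le(C_0\sigma+C\delta+o(1))M^{d-2}$. Hence \eqref{G2} holds with a constant $C_0$.

Finally let $\bar u(Y)=0$. By \eqref{SP}, the sum of $\bar u(y)^2$ over the cells $y\notin Z$ contained in $B(Y,2^{d+1})$ is at most $C_0K_1M^2$. From \eqref{prod} and the bound on $\cE(v^z_Q)$ we get
$$
\cE(T_Yu)\le C_0+C_0K_1^2+CM^{-2}.
$$
The induction closes if we choose $K_1\ge C_0$ and then $K_2\ge C_0K_1^2$, both larger than the constants of level~$0$.
\end{proof}

\section{A compactness theorem}\label{s4}
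From now on $p>p_0$. In this section we only need the energies $G_n$, so $s=0$.

\begin{theorem}[compactness theorem]\label{tcomp}
Almost surely, for every regular family of obstacles and all $\lambda_0<\lambda_1$ in $[0,1]$ there exist functions $u_n$ with
$$
g^-_{\lambda_1}\le u_n\le g^+_{\lambda_1},\qquad G_n(u_n)\le\cM_{\lambda_0}(G_n),
$$
a subsequence of which converges to an element of $\cX$.
\end{theorem}

The proof is based on two estimates for harmonic functions.

\begin{lemma}[decay of the energy]\label{ldecay}
There is $\alpha>0$, depending only on $d,N,K_1,K_2$, such that if $U$ is admissible of size $t_0$ and $u$ is harmonic on $B(y,t_0)\subset U$, then
$$
\cE(u;B(y,t))\le C(t/t_0)^{d-2+2\alpha}\cE(u;B(y,t_0)),\qquad1\le t\le t_0 .
$$
\end{lemma}

\begin{proof}
By iteration it suffices to find $\alpha,\theta\in(0,1)$ such that
\begin{equation}\label{onestep}
\cE(u;B(y,\theta t))\le\theta^{d-2+2\alpha}\cE(u;B(y,t))\qquad\hbox{for }C\le t\le t_0.
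\end{equation}
Consider any sequence of structures with constants $K_1,K_2$, of admissible sets and of harmonic functions, with $t\to\infty$. Let $\tau$ be the largest power of $N$ below $t/C_0$. Let $\Omega$ be the union of the grid cubes of side $\tau$ in $U$ that are at most $r$ adjacency steps from the one containing $y$. For large $C_0$ we have $B(y,4\tau)\subset\Omega\subset B(y,t/2)$. We normalize $\cE(u;B(y,t))=\tau^{d-2}$ and shrink lengths by $\tau$. Along a subsequence $\Omega$ becomes a fixed connected union of unit cubes, whose interior we endow with its geodesic distance, and $y$ tends to a point $x_0$ of the completion. Let $B_a$ denote the geodesic balls centred at $x_0$.

By \eqref{mey}, the densities $\tau^2e_\cdot(u)$ converge weakly in $L^{1+\beta}(B_3)$ to some $\mu$, up to subsequences. By \eqref{prod}, the vector fields with components $\tau e_\cdot(u,\hat\ell_{z}\star1)$, where $z$ runs over the coordinate vectors, converge weakly in $L^2(B_3)$ to a field $J$ with $|J|^2\le C\mu$. By \eqref{G1} and the extension across $Z$, after subtracting constants $\bar u$ converges in $L^2$ to some $g\in H^1(\Omega)$, with $|\nabla g|^2\le C\mu$ on $B_3$.

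Let $\varphi$ be Lipschitz for the geodesic distance and supported in $B_3$, and evaluate it at the centres of the cells. Its difference quotients converge boundedly and almost everywhere, by Rademacher's theorem. Using \eqref{prod} we can pass to the limit in $\cE(u,\hat\varphi\star1)=0$ and $\cE(u,\hat\varphi\star u)=0$, which gives
$$
\int\langle J,\nabla\varphi\rangle=0,\qquad\int\varphi\mu+\int g\langle J,\nabla\varphi\rangle=0 .
$$
The metric space $\Omega$ is doubling and supports the $L^1$-Poincar\'e inequality, by the chaining used for \eqref{SP}. In particular Lipschitz functions are dense in $H^1(\Omega)$, and the first identity extends to the test function $\varphi g$. As in the div-curl lemma we deduce $\mu=\langle J,\nabla g\rangle$. Therefore
$$
{\rm div}\,J=0,\qquad\langle J,\nabla g\rangle\ge c|\nabla g|^2,\qquad|J|\le C|\nabla g| ,
$$
so that $g$ is a quasiminimizer of the Dirichlet integral on $B_3$. On such metric spaces quasiminimizers are locally H\"older continuous, with an exponent $2\alpha$ and constants that depend only on the doubling, Poincar\'e and quasiminimality constants \cite{KS}. By Caccioppoli's inequality, $\int_{B_a}\mu\le Ca^{d-2+4\alpha}$ for $a\le1$. Thus the upper limit of $\cE(u;B(y,\theta t))/\cE(u;B(y,t))$ is at most $C\theta^{d-2+4\alpha}$ along every sequence, and \eqref{onestep} follows for small $\theta$.
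\end{proof}

We now regard functions as defined on whole cells, including their removed parts. A bounded function $u$ is {\em tame} on a set $A$ of cells of level $k$ if it is harmonic on $A$ and satisfies the following maximum principle. Let $W$ be a connected set of retained cells of some level $j\le k$, contained in $A$, and adjacent to at least one other retained cell of that level. Then the values of $u$ on $W$ lie between the infimum and the supremum of $u$ on these adjacent cells.

\begin{lemma}[decay of the oscillation]\label{losc}
If $Y$ is a good cell of level $k+1$, $u$ is tame on $B(Y,r)$ and $y\subset Y$ has level $k$, then $\osc_{B(y,r)}u\le{1\over2}\osc_{B(Y,r)}u$.
\end{lemma}

\begin{proof}
We show at the same time, by induction on the level, that
\begin{equation}\label{G4}
\kappa\,(\osc_yu)^2\le K_3\,e_y^+(u)\qquad\hbox{if $y$ is good and $u$ is tame on }B(y,r).
\end{equation}
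At level $0$ this holds because harmonic functions for $b_0$ are constant on cells. Assume \eqref{G4} at level $k$, with $\kappa=1$. Let $A$ be the set of cells of $S$ within graph distance $2M$ of $Y$, and let $H^2=M^{2-d}\cE(u;A)$. Consider cells $y,y'$ at bounded graph distance from $Y$, and let $t$ be their mutual graph distance.

If $y,y'\notin Z$, we compare the means of $\bar u$ on the successive grid cubes containing them. By \eqref{SP} and Lemma \ref{ldecay} we get $|\bar u(y)-\bar u(y')|\le C(t/M)^\alpha H$. The same lemma and \eqref{G4} give $\osc_yu\le CK_3^{1/2}M^{-\alpha}H$. If $y\in Z$, we apply the maximum principle to its component in $Z\cap S$. The cells adjacent to this component lie outside $Z$ and at bounded graph distance from $y$. In all cases
\begin{equation}\label{hold}
\osc_{y\cup y'}u\le C\bigl((t/M)^\alpha+(1+K_3^{1/2})M^{-\alpha}\bigr)H .
\end{equation}
Taking $y,y'\subset Y$, we obtain \eqref{G4} at level $k+1$ with $K_3=C$, for large $M$.

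By \eqref{hold} we also have $\osc_{B(y,r)}u\le CM^{-\alpha}H$, so it remains to show that $H\le C\osc_{B(Y,r)}u$. Subtracting a constant, we may assume $|u|\le\osc_{B(Y,r)}u$ on $B(Y,r)$. Truncating a function $\hat\chi\star1$ to $[0,1]$, we find $\varphi$ equal to $1$ within graph distance $d$ of $A$, supported within graph distance $3M$ of $Y$, and with $\cE(\varphi)\le CM^{d-2}$. Since $\cE(u,\varphi^2u)=0$,
$$
\cE(u;A)\le\cE(\varphi u)=\iint b_0(x,x')u(x)u(x')(\varphi(x)-\varphi(x'))^2\,dx\,dx'\le CM^{d-2}\bigl(\osc_{B(Y,r)}u\bigr)^2,
$$
where $b_0$ carries the normalization $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{tcomp}}]
Let $k_n=\lfloor n/m\rfloor$. After dilation by $N^n$, the family $\cS_{n-mk}$ is a layout of level $k$, for all $k\le k_n$. Consider the event that every retained cell of level $k_n-2i$ is contained in a good cell with level in $(k_n-2i,k_n-i]$. Applying \eqref{dec} $i$ times, we see that it fails with probability at most $M^{d(2i+1)}M^{-3di}$. By Fatou's lemma, almost surely there are $j_0$ and infinitely many $n$ for which these events hold for all $i=2^j$ with $j\ge j_0$ and $2i\le k_n$. We restrict to such $n$.

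Among the functions between $g^-_\lambda$ and $g^+_\lambda$ we minimize $G_n$, among the minimizers we minimize $G_{n-1}$, and so on down to $G_0$. By weak compactness this yields a function $u_{n,\lambda}$. We claim that it is tame on $B(Y,r)$ whenever the obstacles are constant on $B(Y,2r)$. Indeed, a variation supported in $B(Y,r)$ can be truncated back between the obstacles without increasing the energy, which gives harmonicity. If the maximum principle failed on a set $W\subset\cS_j$, truncation on $W$ would decrease $G_j$ strictly without increasing $G_{j+1},\dots,G_n$.

Let $u_n$ be the average of $u_{n,\lambda}$ over $n$ equally spaced values $\lambda\in[\lambda_0,\lambda_1]$. It satisfies the required bounds, by convexity. Fix $i$, and let $Y$ be a cell of level $k_n-i$. By regularity, $u_{n,\lambda}$ is tame on $B(Y,r)$ except for a fraction $O(M^{-i}+1/n)$ of these values. For the others, Lemma \ref{losc} halves the oscillation at every good cell along each line of descent from $Y$. By the choice of $n$, the number of such cells tends to infinity with the depth, uniformly in $n$ and in the line. Letting the depth and then $i$ tend to infinity, we get
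$$
\lim_{j\to\infty}\ \limsup_n\ \max\{\osc_{Q\cup Q'}u_n:\ Q,Q'\in\cS_j\hbox{ equal or adjacent}\}=0 .
$$
Choose a subsequence along which the means of $u_n$ on all $N$-adic cubes converge. The step functions formed with the limits are a Cauchy sequence for $\|\cdot\|$. Their limit $f$ belongs to $\cX$, and $u_n\to f$.
\end{proof}

\section{Definition of the renormalization constants}\label{s5}

\begin{theorem}[comparison of minimum values]\label{tcompare}
Let $H_n=G_{n+1}$ or $H_n=F_n$. There is a deterministic $\gamma_H\in(0,\infty)$ such that almost surely, for every regular family of obstacles and every $\tau>0$,
$$
\sum_n\int_0^1\Bigl|\log{\tau^n+\cM_\lambda(H_n)/\gamma_H\over\tau^n+\cM_\lambda(G_n)}\Bigr|\,d\lambda<+\infty .
$$
\end{theorem}

To prove this we study the derivative of the energy in $s$. Let $\psi_y$ be defined as $e_y$, with the kernel $s(1-s)(b_1-b_0)$ in place of $b_s$, so that $|\psi_y(u)|\le e_y(u)$. For $c\in\rr$ let
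$$
O_y(c)=\sup\{|\psi_y(u)-c\,e_y(u)|:\ u\hbox{ harmonic on }B(y,r),\ e_y^+(u)\le1\}.
$$
This quantity is $1$-Lipschitz in $c$, and depends only on the medium within distance $R$ of $y$.

\begin{proposition}[contraction]\label{pcontr}
There is a bounded measurable function $c(s)$ such that $\EE\,O_y(c(s))\le C'2^{-k}$ for every cell $y$ of every layout of level $k$, with $C'$ independent of $k$ and $s$.
\end{proposition}

\begin{proof}
Let $\beta'=\beta/(1+\beta)\le1/2$ and $\nu=2d/\beta'$. We construct numbers $c_k$, starting from $c_0=0$, such that
$$
a_k=\sup_{S,\,y}\bigl(\EE\,O_y(c_k)^\nu\bigr)^{1/\nu}
$$
satisfies $a_{k+1}\le a_k/2$ and $|c_{k+1}-c_k|\le C\delta^{-d/\nu}a_k$. Here the supremum is over the layouts of level $k$. Since $a_0\le1$, the claim then holds with $c(s)=\lim c_k$. All our constructions are measurable in $s$.

Given $c_k$, write $O_y=O_y(c_k)$ and $\tilde\psi_y=\psi_y-c_ke_y$. By polarization, for $u,v$ harmonic on $B(y,r)$,
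\begin{equation}\label{polar}
|\tilde\psi_y(u,v)|\le O_y\,e_y^+(u)^{1/2}e_y^+(v)^{1/2}.
\end{equation}
Let $Q^*$ consist of the cells of $Q$ at distance at least $\delta L$ from its complement. If $Q$ is clean, then $w^z$ is harmonic on $Q^\circ$, and \eqref{mey} gives
\begin{equation}\label{meyw}
\sum_{y\in Q^*}e^+_y(w^z)^a\le C\delta^{d(1-a)}|Q||z|^{2a},\qquad1\le a\le1+\beta .
\end{equation}
Define a symmetric matrix by $|Q|\langle\Psi(Q)z,z\rangle=\sum_{y\in Q^*}\tilde\psi_y(w^z)$ if $Q$ is clean, and by $\Psi(Q)=0$ otherwise. By \eqref{meyw} and H\"older's inequality, $(\EE|\Psi(Q)|^\nu)^{1/\nu}\le C\delta^{-d/\nu}a_k$. In the full layout, symmetry gives $\EE\Psi(Q)=\psi_*{\rm Id}$. We set
$$
c_{k+1}=c_k+\psi_*/\sigma ,
$$
so that $|c_{k+1}-c_k|\le C\delta^{-d/\nu}a_k$.

Let $Y$ be a good cell of level $k+1$, and let $u$ be harmonic on $B(Y,r)$ with $e^+_Y(u)\le1$. For functions of the cells $y\subset Y$ write $\|f\|_a^a=M^{-d}\sum|f(y)|^a$. By \eqref{mey},
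\begin{equation}\label{meyu}
\|M^de^+_\cdot(u)\|_{1+\beta}\le C .
\end{equation}
Take the cubes $V$ and the vectors $z_V$ from Lemma \ref{lapp}. By \eqref{app1} and Jensen's inequality, the function equal to $M^d|z_V|^2$ on $V$ satisfies the same bound. Let $W$ be the union of the sets $Q^*$ with $Q$ in one of the cores, so that $|Y\setminus W|\le C\delta M^d$. We estimate $\tilde\psi_Y(u)=\sum_{y\subset Y}\tilde\psi_y(u)$ in three parts.

First, H\"older's inequality and \eqref{meyu} give
$$
\sum_{y\in Y\setminus W}|\tilde\psi_y(u)|\le C\delta^{\beta'-1/\nu}\|O\|_\nu .
$$
Second, on $W\cap V^-$ we replace $u$ by $w=w^{z_V}$. The error is $\tilde\psi_y(u-w,u+w)$. Let $1/a=1-2/\nu$, so that $a\le1+\beta$. By \eqref{polar}, \eqref{app2}, \eqref{meyw} and \eqref{meyu}, the total error is at most
$$
\|O\|_\nu\,\bigl\|\chi_WM^de^+_\cdot(u-w)\bigr\|_1^{1/2}\,\bigl\|\chi_WM^de^+_\cdot(u+w)\bigr\|_a^{1/2}\le C\delta^{1/2-d/\nu}\|O\|_\nu .
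$$
Third, what remains is $\sum_V\sum_{Q\subset V^-}|Q|\langle\Psi(Q)z_V,z_V\rangle$. By H\"older's inequality it differs from $\psi_*\sum_V|V^-||z_V|^2$ by at most $C\sum_{i\le I}X_i$, where $X_i^\nu$ is the mean, over all grid cubes $V\subset Y$ of side $L_i$, of
$$
\Bigl|{1\over|V^-|}\sum_{Q\subset V^-}|Q|\Psi(Q)-\psi_*{\rm Id}\Bigr|^\nu .
$$
On the other hand, \eqref{meyu}, \eqref{app2} and \eqref{fine} give $|e_Y(u)-\sigma\sum_V|V^-||z_V|^2|\le C\delta^{\beta'}$. The main terms cancel by the choice of $c_{k+1}$. Since $d/\nu=\beta'/2$, we obtain
$$
O_Y(c_{k+1})\le C\delta^{\beta'/2}\bigl(\|O\|_\nu+a_k\bigr)+C\sum_{i\le I}X_i\qquad\hbox{if $Y$ is good.}
$$
Given a layout $S$ satisfying (i), the matrices $\Psi(Q)$ that occur in $X_i$ have the law of the full layout and split into $2^d$ classes of independent matrices. By the Marcinkiewicz--Zygmund inequality, the $L^\nu$-norm of $\sum_iX_i$ is at most $CI(L/L_1)^{d/2}\delta^{-d/\nu}a_k\le C\delta^{1/2}a_k$. Hence the good event contributes at most $C\delta^{\beta'/2}a_k$ to $a_{k+1}$.

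If $Y$ is bad, we use the trivial bound $O_Y(c_{k+1})\le C\max_{y\subset Y,\,y\in S}O_y+|c_{k+1}-c_k|$. By \eqref{dec},
$$
\EE\bigl[\max_yO_y^\nu\,\chi_{\{Y\ {\rm bad}\}}\bigr]\le M^{-2d}a_k^\nu .
$$
Altogether $a_{k+1}\le C\bigl(\delta^{\beta'/2}+\delta^{-d/\nu}M^{-2d/\nu}\bigr)a_k$, which is at most $a_k/2$ for small $\delta$ and large $M$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{tcompare}}]
Constants may now depend on $M$, $p$, $\tau$ and the obstacles. Let
$$
\cM(s,\lambda)=\cM_\lambda((1-s)G_n+sH_n),\qquad\tilde c(s)={c(s)\over s(1-s)} .
$$
The function $\cM$ is concave in $s$ and non-increasing in $\lambda$. Since admissible functions are bounded, both $\cM$ and its Lipschitz constant in $s$ are at most $C\e_n^{-2}$.

We work at the level $k=\lfloor(1-\vartheta)n/m\rfloor$, with $\vartheta>0$ so small that $N^{d\vartheta}<2^{(1-\vartheta)/m}$. In the original variables its cells have side $h=\e_{n-mk}\le N^{-\vartheta n}$, and we use the original scaling for the energies. There are at most $CN^{d\vartheta n}$ cells. By Proposition \ref{pcontr}, the expectation of $\Theta_n(s)=\max_yO_y(c(s))$ decays exponentially in $n$, uniformly in $s$.

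\smallskip
{\em Step 1: the derivative of the minimum.} Let $u_\lambda$ be a minimizer for $\cM(s,\lambda)$, and let $P_\lambda$ be the set of cells $y$ such that the obstacles are not constant on $B(y,2r)$. As in the proof of Theorem \ref{tcomp}, $u_\lambda$ is harmonic on $B(y,r)$ for $y\notin P_\lambda$. At points of differentiability, $s(1-s)\partial_s\cM=\sum_y\psi_y(u_\lambda)$. Hence
$$
s(1-s)\,|\partial_s\cM-\tilde c\,\cM|\le C\Theta_n(s)\cM+C\cE(u_\lambda;P_\lambda).
$$
We estimate the last term on average in $\lambda$. Divide $[0,1]$ into intervals of length comparable to $h^{1/2}$, and let $\lambda'$ be the right endpoint of the one containing $\lambda$. Since $u_\lambda$ is admissible for $\lambda'$, the variational inequality gives $\cE(u_\lambda-u_{\lambda'})\le\cM(s,\lambda)-\cM(s,\lambda')$. So, for $\eta\ge0$ with $\eta+\cM(s,1)>0$,
$$
{\cE(u_\lambda;P_\lambda)\over\eta+\cM(s,\lambda)}\le2\log{\eta+\cM(s,\lambda)\over\eta+\cM(s,\lambda')}+2\,{\cE(u_{\lambda'};P_\lambda)\over\eta+\cM(s,\lambda')} .
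$$
If $\eta+\cM(s,1)\ge e^{-Cn}$, the integral of the first term is at most $Cnh^{1/2}$, by monotonicity and telescoping. Each cell belongs to $P_\lambda$ for a set of $\lambda$ of measure at most $Ch$. The second term therefore has integral at most $Ch$ on each of the $Ch^{-1/2}$ intervals. Thus, for almost every such $s$,
\begin{equation}\label{deriv}
\int_0^1{|\partial_s\cM-\tilde c\,\cM|\over\eta+\cM}\,d\lambda\le C\,{\Theta_n(s)+nh^{1/2}\over s(1-s)} .
\end{equation}
For an integer $j\ge2d+1$ let $s_n=\e_n^j$ and
$$
\xi_n=\int_{s_{n+1}}^{1-s_{n+1}}{\Theta_n(s)+nh^{1/2}\over s(1-s)}\,ds .
$$
Then $\EE\xi_n$ decays exponentially. Almost surely $\sum\xi_n<\infty$ for all $j$, and this event does not depend on the obstacles.

\smallskip
{\em Step 2: the integral of $\tilde c$ converges.} Take the constraints $0\le u\le1$, with $u=0$ on $\{x_1<t\}$ and $u=1$ on $\{x_1>1-t\}$, where $t=(2-\lambda)/8$. On the event of Remark \ref{rcross} we have $\cM\ge c\,\e_n^{2d-2}$ for large $n$. This follows from \eqref{chain}, and from \eqref{G1} at level $0$ in the case of $F_n$. For $s'\in[s_{n+1},s_n]$, the Lipschitz bound then gives $|\log\cM(s_n,\lambda)-\log\cM(s',\lambda)|\le C\e_n$. Integrating \eqref{deriv} with $\eta=0$, we get on this event
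$$
\Bigl|\int_{s'}^{s_n}\tilde c(s)\,ds\Bigr|\le C\e_n+C\xi_n .
$$
The left-hand side is deterministic and the event has positive probability, so we may replace $\xi_n$ by $\EE\xi_n$. The same argument applies near $s=1$. Therefore the improper integral in
$$
\gamma(s)=\exp\int_0^s\tilde c(s')\,ds'
$$
converges for all $s\in[0,1]$. The function $\gamma(s)$ is continuous and positive, and $\gamma(s_n)-1$ and $\gamma(1-s_n)-\gamma(1)$ decay exponentially. We set $\gamma_H=\gamma(1)$.

\smallskip
{\em Step 3: conclusion.} Given the obstacles and $\tau$, choose $j$ so that $\tau^n\ge\e_n^{j-3}$. We have
$$
\partial_s\log\bigl(\tau^n+\cM/\gamma(s)\bigr)={\partial_s\cM-\tilde c\,\cM\over\tau^n\gamma(s)+\cM}.
$$
By \eqref{deriv} with $\eta=\tau^n$, the increment of this logarithm over $[s_n,1-s_n]$ has norm at most $C\xi_n$ in $L^1(d\lambda)$. Its increments over $[0,s_n]$ and $[1-s_n,1]$ are exponentially small, by Step 2 and the Lipschitz bound. Summing over $n$ proves the theorem.
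\end{proof}

\begin{definition}[renormalization constants]
We denote by $\rho$ the value of $\gamma_H$ for $H_n=G_{n+1}$, and by $\gamma$ its value for $H_n=F_n$.
\end{definition}

\begin{corollary}\label{cmin}
Almost surely, for every regular family of obstacles and almost every $\lambda$, the limits
$$
\mu(\lambda)=\lim_n\rho^{-n}\cM_\lambda(G_n)=\gamma^{-1}\lim_n\rho^{-n}\cM_\lambda(F_n)
$$
exist and are finite. If moreover $\cM_\lambda(G_n)\ge c\,\e_n^{2d-2}$ for large $n$, then $\mu(\lambda)>0$.
\end{corollary}

\begin{proof}
Take $\tau=\rho$ in Theorem \ref{tcompare}. For almost every $\lambda$, the sequence $\log(1+\rho^{-n}\cM_\lambda(G_n))$ has summable increments, and its difference from $\log(1+\gamma^{-1}\rho^{-n}\cM_\lambda(F_n))$ tends to $0$. For the last claim take $\tau=N^{-2d}$. Dropping $\tau^n$ then changes the logarithms by $O(\e_n^2)$, so that $\log(\rho^{-n}\cM_\lambda(G_n))$ has summable increments.
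\end{proof}

\section{Homogenization}\label{s6}
We can now prove the main result. The $\Gamma$-limits refer to the convergence of Definition \ref{dconv}.

\begin{theorem}\label{main}
Let $d,N\ge2$ and $\Lambda\ge4$. There is $p_0<1$ such that for every $p\in(p_0,1)$ there exist a number $\rho\in(0,p]$ and a functional $F:\cX\to[0,+\infty]$, depending only on the realization of the fractal percolation, with the following properties. For every kernel $b^\omega$ as in Section {\rm\ref{s2}} there is a deterministic $\gamma\in(0,\infty)$ such that almost surely
$$
\mathop{\Gamma\hbox{\rm-lim}}_{n\to\infty}\rho^{-n}G_n=F,\qquad\mathop{\Gamma\hbox{\rm-lim}}_{n\to\infty}\rho^{-n}F_n=\gamma F .
$$
Moreover, almost surely:
\begin{itemize}
\item[\rm(a)] $F$ is a lower semicontinuous quadratic form, and its domain $\{F<+\infty\}$ is dense in $\cX$;
\item[\rm(b)] $F(\varphi\circ f)\le F(f)$ for every $1$-Lipschitz $\varphi:\rr\to\rr$;
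\item[\rm(c)] $F(f+g)=F(f)+F(g)$ if $f,g$ are in the domain and $f$ is constant near the support of $g$;
\item[\rm(d)] $F(f)=0$ if and only if the largest oscillation of $f$ on a component of $\cS_n$ tends to $0$.
\end{itemize}
\end{theorem}

The link with the previous sections is the following construction.

\begin{proposition}[approximation by regular obstacles]\label{pobst}
For $f\in\cX$ and $\eta>0$ there exist $j$ and a regular family such that, almost everywhere on $D_j$ and for all $\lambda$,
$$
[f-\eta,f+\eta]\subset[g^-_\lambda,g^+_\lambda]\subset[f-C_1\eta,f+C_1\eta],\qquad C_1=2^d+2 .
$$
\end{proposition}

\begin{proof}
Choose $j$ such that $f$ oscillates by at most $\eta$ on the union of any two equal or adjacent cubes of $\cS_j$. Let $\dist_j$ be the geodesic distance in the interior of $D_j$. For $x$ in this set, consider the open cubes $Q$ of $\cS_j$ with $\dist_j(x,Q)\le\lambda\e_j/2$. Let $g^+_\lambda(x)$ be $\eta$ plus the supremum of $f$ on these cubes, and define $g^-_\lambda$ symmetrically. Outside $D_j$ take constant obstacles. The cubes in question lie within graph distance $2^d$ of the cube of $x$, which gives the inclusions. For $i\ge j$, on a ball of radius $2r$ of the graph $\cS_i$ only boundedly many $Q$ are involved, and each function $\dist_j(\cdot,Q)$ varies by at most $C_0\e_i$. Hence the family is regular.
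\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
We fix a realization for which Theorem \ref{tcomp} and Corollary \ref{cmin} hold. Let
$$
m_n(f,\eta)=\rho^{-n}\min\{G_n(u):\ \|u-f\|_{L^\infty(D_n)}\le\eta\}.
$$
The lower and upper $\Gamma$-limits at $f$ are $\sup_\eta\liminf_nm_n(f,\eta)$ and $\sup_\eta\limsup_nm_n(f,\eta)$. For the family of Proposition \ref{pobst} and almost every $\lambda$,
\begin{equation}\label{sand}
\limsup_nm_n(f,C_1\eta)\le\mu(\lambda)\le\liminf_nm_n(f,\eta).
\end{equation}
Letting $\eta\to0$, we see that the two $\Gamma$-limits have a common value $F(f)$. The inequalities \eqref{sand} hold with the same $\mu(\lambda)$ for $F_n/\gamma$, so $\rho^{-n}F_n$ $\Gamma$-converges to $\gamma F$.

A $\Gamma$-limit of non-negative quadratic forms is a lower semicontinuous quadratic form \cite{DM}. To prove density, we apply Theorem \ref{tcomp} to the same family, with $\lambda_1=1$ and $\lambda_0$ such that $\mu(\lambda_0)$ exists. We obtain $f'\in\cX$ with $\|f'-f\|\le C_1\eta$ and $F(f')\le\mu(\lambda_0)<\infty$. This proves (a).

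Property (b) follows by composing a recovery sequence with $\varphi$. For (c), take recovery sequences $u_n\to f$ and $v_n\to g$. Composing them with contractions that tend to the identity, we may assume that, on $D_n$, $u_n$ is constant near the support of $g$ and $v_n$ vanishes outside this support. Then $G_n(u_n\pm v_n)=G_n(u_n)+G_n(v_n)$ for large $n$. Hence $F(f\pm g)\le F(f)+F(g)$, and the parallelogram identity gives equality.

If the oscillation in (d) tends to $0$, then $f$ is a limit of functions of zero energy. Otherwise, being non-increasing in $n$, it stays above $3C_1\eta$ for some $\eta>0$. For large $n$, every function between the obstacles of Proposition \ref{pobst} then has means differing by at least $\eta$ on two cubes of one component of $\cS_n$. By \eqref{chain} and Corollary \ref{cmin} we have $\mu(\lambda)>0$ for almost every $\lambda$, and \eqref{sand} gives $F(f)>0$.

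Finally, consider the obstacles of Step 2 in the proof of Theorem \ref{tcompare}. A fixed Lipschitz test function shows that $\EE\,\cM_\lambda(G_n)\le C\,\EE|D_n|=Cp^n$. On the event of Remark \ref{rcross} we have $\mu(\lambda)>0$ for almost every $\lambda$. By Fatou's lemma, $\rho\le p$.
\end{proof}

\begin{remark}\rm
On the event of Remark \ref{rcross}, (a) and (d) give functions with $0<F(f)<\infty$: any $f$ in the domain with $\|f-x_1\|<1/4$ will do. Hence no other value of $\rho$ gives a non-trivial limit. The form $F$ is carried by the Lebesgue-null set $\bigcap_nD_n$. It is not deterministic, since this set is empty with positive probability.
\end{remark}

\section{Effective conductances}\label{s7}
Let $A_0,A_1\subset D$ be disjoint non-empty compact sets. For $0<t<\dist(A_0,A_1)/2$, let $A_i^t$ be the open $t$-neighbourhood of $A_i$. We define
\begin{eqnarray*}
{\rm Cap}_n(t)&=&\min\{F_n(u):\ u=0\hbox{ on }A_0^t,\ u=1\hbox{ on }A_1^t\},\\
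{\rm Cap}(t)&=&\inf\bigl\{F(f):\ f\in\cX,\ \|f-i\|_{L^\infty(A_i^t\cap D_n)}\to0\hbox{ for }i=0,1\bigr\}.
\end{eqnarray*}

\begin{theorem}\label{cond}
Let $p\in(p_0,1)$. Almost surely, for all $A_0,A_1$ and all but countably many $t$,
$$
\lim_{n\to\infty}\rho^{-n}\,{\rm Cap}_n(t)=\gamma\,{\rm Cap}(t)<+\infty .
$$
If for every $n$ some component of $\cS_n$ meets both $A_0$ and $A_1$, the limit is positive. Otherwise it vanishes for small $t$. The same holds for the networks $G_n$, with $\gamma=1$.
\end{theorem}

\begin{proof}
We may add the constraint $0\le u\le1$. The functions $\dist(\cdot,A_i)$ are Lipschitz, so on every compact interval of values of $t$ the constraints form a regular family, after a decreasing affine change of parameter. By Corollary \ref{cmin}, $\gamma^{-1}\rho^{-n}{\rm Cap}_n(t)$ has a finite limit $\mu(t)$ for almost every $t$, and $\mu$ is non-decreasing.

Let $f$ be admissible for ${\rm Cap}(t)$ and let $u_n$ be a recovery sequence. For small $\eta>0$, the truncation of $(u_n-\eta)/(1-2\eta)$ to $[0,1]$ satisfies the constraints on $D_n$ for large $n$. Hence $\limsup_n\rho^{-n}{\rm Cap}_n(t)\le\gamma\,{\rm Cap}(t)$. On the other hand, Theorem \ref{tcomp} and the lower bound in Theorem \ref{main} give ${\rm Cap}(t)\le\mu(t_2)$ whenever $t_2>t$ and $\mu(t_2)$ exists. So, for almost all $t_1<t<t_2$,
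$$
\gamma\mu(t_1)\le\liminf_n\rho^{-n}{\rm Cap}_n(t)\le\limsup_n\rho^{-n}{\rm Cap}_n(t)\le\gamma\,{\rm Cap}(t)\le\gamma\mu(t_2).
$$
This proves convergence except at the jumps of $\mu$. Positivity follows from \eqref{chain} and Corollary \ref{cmin}. If no component of some $\cS_j$ meets both sets, the same is true of $A_0^t$ and $A_1^t$ for small $t$, and then ${\rm Cap}_n(t)=0$ for $n\ge j$. The proof for $G_n$ is identical.
\end{proof}

\begin{thebibliography}{99}\frenchspacing

\bibitem{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.

\bibitem{AK} S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. {\em Invent. Math.} {\bf242} (2025), 895--1086.

\bibitem{AS} S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. {\em Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf49} (2016), 423--481.

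\bibitem{BB1} M.T. Barlow and R.F. Bass. The construction of Brownian motion on the Sierpinski carpet. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf25} (1989), 225--257.

\bibitem{BB2} M.T. Barlow and R.F. Bass. Brownian motion and harmonic analysis on Sierpinski carpets. {\em Canad. J. Math.} {\bf51} (1999), 673--744.

\bibitem{BBKT} M.T. Barlow, R.F. Bass, T. Kumagai and A. Teplyaev. Uniqueness of Brownian motion on Sierpi\'nski carpets. {\em J. Eur. Math. Soc.} {\bf12} (2010), 655--701.

\bibitem{BP} A. Braides and A. Piatnitski. Homogenization of random convolution energies in heterogeneous and perforated domains. arXiv preprint, 2019.

\bibitem{BK} J. Bricmont and A. Kupiainen. Random walks in asymmetric random environments. {\em Comm. Math. Phys.} {\bf142} (1991), 345--420.

\bibitem{CC} S. Cao and Z.-Q. Chen. Convergence of resistances on generalized Sierpi\'nski carpets. arXiv:2402.01949.

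\bibitem{CCD} J.T. Chayes, L. Chayes and R. Durrett. Connectivity properties of Mandelbrot's percolation process. {\em Probab. Theory Related Fields} {\bf77} (1988), 307--324.

\bibitem{DM} G. Dal Maso. {\em An Introduction to $\Gamma$-Convergence}. Birkh\"auser, Boston, 1993.

\bibitem{DMM} G. Dal Maso and L. Modica. Nonlinear stochastic homogenization and ergodic theory. {\em J. Reine Angew. Math.} {\bf368} (1986), 28--42.

\bibitem{Do} J.R. Dorronsoro. A characterization of potential spaces. {\em Proc. Amer. Math. Soc.} {\bf95} (1985), 21--31.

\bibitem{Fa} A. Faggionato. Stochastic homogenization of random walks on point processes. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf59} (2023), 662--705.

\bibitem{GM} M. Giaquinta and G. Modica. Regularity results for some classes of higher order non linear elliptic systems. {\em J. Reine Angew. Math.} {\bf311/312} (1979), 145--169.

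\bibitem{Ha} B.M. Hambly. Brownian motion on a random recursive Sierpinski gasket. {\em Ann. Probab.} {\bf25} (1997), 1059--1102.

\bibitem{HKKZ} B.M. Hambly, T. Kumagai, S. Kusuoka and X.Y. Zhou. Transition density estimates for diffusion processes on homogeneous random Sierpinski carpets. {\em J. Math. Soc. Japan} {\bf52} (2000), 373--408.

\bibitem{KS} J. Kinnunen and N. Shanmugalingam. Regularity of quasi-minimizers on metric spaces. {\em Manuscripta Math.} {\bf105} (2001), 401--423.

\bibitem{Ko} S.M. Kozlov. Harmonization and homogenization on fractals. {\em Comm. Math. Phys.} {\bf153} (1993), 339--357.

\bibitem{KZ} S. Kusuoka and X.Y. Zhou. Dirichlet forms on fractals: Poincar\'e constant and resistance. {\em Probab. Theory Related Fields} {\bf93} (1992), 169--196.

\bibitem{Ma} B.B. Mandelbrot. Intermittent turbulence in self-similar cascades: divergence of high moments and dimension of the carrier. {\em J. Fluid Mech.} {\bf62} (1974), 331--358.

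\bibitem{MY} J. Miller and Y. Yuan. Existence and uniqueness of the canonical Brownian motion in non-simple conformal loop ensemble gaskets. arXiv:2512.04807.

\bibitem{PZ} A. Piatnitski and E. Zhizhina. Stochastic homogenization of convolution type operators. {\em J. Math. Pures Appl.} {\bf134} (2020), 36--71.

\bibitem{SH} {\em Stochastic homogenization on generalized unbounded Sierpi\'nski carpets}. Preprint, arXiv:2612.28573.

\bibitem{SZ} A.-S. Sznitman and O. Zeitouni. An invariance principle for isotropic diffusions in random environment. {\em Invent. Math.} {\bf164} (2006), 455--567.

\bibitem{ZG} A. Zatorska-Goldstein. Very weak solutions of nonlinear subelliptic equations. {\em Ann. Acad. Sci. Fenn. Math.} {\bf30} (2005), 407--436.

\end{thebibliography}
\end{document}
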